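\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\otop}{\omega_{\mathrm{top}}}
\newcommand{\obot}{\omega_{\mathrm{bot}}}

\begin{document}

\title[Crystallographic groups in dimension seven]{Seven-dimensional crystallographic groups with irreducible linear parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a group of affine transformations acting properly discontinuously and cocompactly on $\R^7$. We prove that the linear part of $\Gamma$ is Zariski dense neither in $\SO(4,3)$ nor in the split group $G_2$. This answers two questions of Abels, Margulis and Soifer. It follows that the Auslander conjecture holds in dimension $7$ for groups with irreducible linear part.
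\end{abstract}

\maketitle

\section{Introduction}

A subgroup $\Gamma$ of $\Aff(\R^d)$ is \emph{crystallographic} if it acts properly discontinuously on $\R^d$ with compact quotient. The torsion-free ones are the fundamental groups of closed complete affine manifolds. The basic algebraic object attached to $\Gamma$ is the Zariski closure of its linear part $L(\Gamma)<\mathrm{GL}(d,\R)$. By Bieberbach's theorem, $\Gamma$ is virtually abelian when this closure is compact. The Auslander conjecture, which goes back to \cite{Aus}, predicts that every crystallographic group is virtually solvable.

Fried and Goldman \cite{FG} proved the conjecture for $d=3$, Tomanov \cite{Tom} for $d\le5$, and Abels, Margulis and Soifer \cite{AMS20} for $d\le 6$. It is also known in all dimensions when $L(\Gamma)$ preserves a quadratic form of signature $(d-1,1)$, by Goldman and Kamishima \cite{GK}, or of signature $(d-2,2)$, by \cite{AMS05}.

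Compactness of the quotient is essential. Answering a question of Milnor \cite{Mil}, Margulis \cite{Mar} found free groups acting properly on $\R^3$. For every odd $n$ there are proper actions on $\R^{2n+1}$ with linear part Zariski dense in $\SO(n+1,n)$ \cite{AMS02}, and the criterion of Smilga \cite{Smi} gives examples for the split group $G_2<\SO(4,3)$. So in dimension $7$ these two groups are not excluded by properness. Cohomological dimension does not exclude them either, since their symmetric spaces have dimensions $12$ and $8$. Abels, Margulis and Soifer \cite{AMS20} single them out as the next obstacle and ask whether either is the Zariski closure of the linear part of a crystallographic group. The partial results known to us need additional dynamical hypotheses: Choi \cite{Choi} treats Anosov linear parts, and Danciger--Zhang \cite{DZ} and Labourie \cite{Lab} exclude proper actions with Hitchin linear part. We answer both questions.

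\begin{theorem}\label{thm:1.1}
There is no crystallographic subgroup of $\Aff(\R^7)$ whose linear part is Zariski dense in $\SO(4,3)$ or in the split group $G_2$.
\end{theorem}

Nothing is assumed about the group beyond properness and cocompactness. In particular, it need not be hyperbolic and its elements need not be regular. Combining the proof with the results quoted above, we obtain the following.

\begin{theorem}\label{thm:1.2}
Let $\Gamma$ be a crystallographic subgroup of $\Aff(\R^7)$. If $L(\Gamma)$ acts irreducibly on $\R^7$, then $\Gamma$ is virtually solvable.
\end{theorem}

\begin{corollary}\label{cor:1.3}
Every closed complete affine $7$-manifold has a finite cover carrying a parallel foliation of dimension strictly between $0$ and $7$.
\end{corollary}

Our point of departure is the method by which J.~Kim and S.~Kim \cite{KK} describe rank one groups with real traces. A polynomial condition satisfied by a discrete group is inherited by its Zariski closure, where it can be tested on convenient elements. For the condition $\det(g-1)=0$ this principle is classical in the present subject, and it reduces Theorem \ref{thm:1.2} to orthogonal groups.

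We also apply it to a condition that is not polynomial, namely that all Margulis invariants have the same sign. We show that this condition passes to the limit as an inequality for a bilinear form on $\Lambda^3\R^7$. If equality held throughout an orbit of $L(\Gamma)$, it would hold on an orbit of the Zariski closure, and highest weight vectors show that it does not. The result is a strict inequality for all but finitely many elements of $\Gamma$, regular or not. For a cocompact group it yields a vector field of nonzero degree at infinity. An Euler class then forces this field into a very special position along an unbounded set, and we show that discreteness leaves no room for such a set.

The sign lemma is due to Margulis \cite{Mar} and to \cite{AMS02}. Multiplying by proximal elements to restore regularity is a device from \cite{AMS95}. For convex cocompact subgroups of $\SO(2,1)$, uniform positivity statements were proved in \cite{GLM,DGK}.

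We do not prove the whole conjecture in dimension $7$, since reducible linear parts are not treated. The Euler class argument also does not extend to $\SO(n+1,n)$ for $n\geq5$.

\section{Preliminaries}

We write an affine map as $\gamma=(g,w)$, where $\gamma x=gx+w$ and $g=L(\gamma)$.

\subsection{The space $\R^{4,3}$}

Let $V=\R^7$ have a basis $e_i$, $-3\le i\le3$, orthonormal for the Euclidean norm $|\cdot|$. Put $Je_i=e_{-i}$ and $\ip{x}{y}=x\cdot Jy$. This form has signature $(4,3)$, and the symbol $\perp$ refers to it. The $(-1)$-eigenspace $P$ of $J$ is negative definite, with orthonormal basis
$$f_i=(e_i-e_{-i})/\sqrt2,\qquad i=1,2,3.$$
Let $G$ be the identity component of $\SO(4,3)$ and let $K=G\cap \mathrm O(7)$. The elements of $K$ commute with $J$. Let $A^+$ consist of the matrices $a$ with
$$ae_{\pm i}=\lambda_i^{\pm1}e_{\pm i},\qquad ae_0=e_0,\qquad \lambda_1\ge\lambda_2\ge\lambda_3\ge1 .$$
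Then $G=KA^+K$. Every coset $gK$ contains exactly one positive definite symmetric matrix, and it has the form $\kappa a\kappa^{-1}$ with $\kappa\in K$ and $a\in A^+$.

Let $W=\Lambda^3V$. Throughout, $\|g\|$ is the operator norm of $g$ \emph{on $W$}, so that $\|\kappa a\kappa'\|=\lambda_1\lambda_2\lambda_3$ and $\|g^{-1}\|=\|g\|$. Define a symmetric form on $W$ and a product $W\times W\to V$ by
$$(x_1\wedge x_2\wedge x_3,\;y_1\wedge y_2\wedge y_3)=-\det\big(\ip{x_i}{y_j}\big),\qquad
\ip{x}{[\omega,\omega']}=\det(x\wedge\omega\wedge\omega').$$
Both are $G$-equivariant. The adjoint of $g$ for $(\ ,\ )$ is $g^{-1}$, and $[\omega',\omega]=-[\omega,\omega']$.

A \emph{null plane} is a totally isotropic $3$-dimensional subspace $A$ of $V$. It is the graph of a Euclidean isometric embedding $\varphi_A:P\to P^\perp$, and we put
$$\omega_A=(f_1+\varphi_Af_1)\wedge(f_2+\varphi_Af_2)\wedge(f_3+\varphi_Af_3).$$
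Let $\mathcal C\subset W$ be the convex cone generated by all the $\omega_A$. Since $G$ is connected, $g\omega_A$ is a positive multiple of $\omega_{gA}$, so $G$ preserves $\mathcal C$.

\begin{lemma}\label{lem:cone}
The following hold.
\begin{enumerate}
\item $(\omega,\omega')\ge0$ for $\omega,\omega'\in\mathcal C$, and $(\omega_A,\omega_B)>0$ if and only if $A\cap B=0$.
\item If $A\cap B=0$, then $v(A,B)=[\omega_A,\omega_B]/(\omega_A,\omega_B)$ spans $(A+B)^\perp$ and satisfies $\ip{v(A,B)}{v(A,B)}=1$. Moreover $v(B,A)=-v(A,B)$, and the class of $v(A,B)$ modulo $A$ does not depend on $B$.
\item Let $N=\mathrm{span}(e_3,e_0,e_{-3})$, and let $e_1\wedge e_2\wedge\tau$, with $\tau\in N$, be the component of $\omega\in\mathcal C$ in $e_1\wedge e_2\wedge N$. Then $|\ip{\tau}{f_3}|\ge|\tau|/\sqrt2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $(\omega_A,\omega_B)=\det(1-\varphi_A^T\varphi_B)$, which is nonnegative because $\varphi_A^T\varphi_B$ has norm at most $1$. It vanishes exactly when $A\cap B^\perp\ne0$, and the null vectors of $B^\perp$ are the vectors of $B$.

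(2) By Witt's theorem the first assertion may be checked on $\mathrm{span}(e_1,e_2,e_3)$ and $\mathrm{span}(e_{-1},e_{-2},e_{-3})$, where the vector is $\pm e_0$. The second follows from skew-symmetry. For $x\in A^\perp$, both $\det(x\wedge\omega_A\wedge\omega_B)$ and $(\omega_A,\omega_B)$ are linear functions of the image of $\omega_B$ in the line $\Lambda^3(V/A^\perp)$. Hence $\ip{x}{v(A,B)}$ is independent of $B$, which gives the last assertion.

(3) Let $n$ run over one half of the null cone of $N$. Then $e_{-1}\wedge e_{-2}\wedge n$ is a nonzero multiple of some $\omega_A$, with a sign that is constant by continuity. Its product with $\omega$ is $-\ip{\tau}{n}$. By (1), $\ip{\tau}{n}$ does not change sign. Therefore $\ip\tau\tau\le0$, which is the stated inequality.
\end{proof}

\subsection{Regular elements}

An element $g\in G$ is \emph{regular} if it has three eigenvalues of modulus greater than $1$, counted with multiplicity. Equivalently, on $W$ it has a single eigenvalue of maximal modulus, and this eigenvalue is simple. The expanding and contracting subspaces $A^+(g)$ and $A^-(g)$ are then transverse null planes, and $\omega_{A^+(g)}$ is the top eigenvector on $W$. The vector $v(g)=v(A^+(g),A^-(g))$ is fixed by $g$, and $v(tgt^{-1})=tv(g)$ for $t\in G$.

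\begin{lemma}\label{lem:limit}
Let $g_k\in G$ and $c_k>0$. Suppose that $c_kg_k$ converges in $\mathrm{End}(W)$ to the map $(\,\cdot\,,\eta')\eta$, where $(\eta,\eta')\neq0$. Then $g_k$ is regular for large $k$, and $v(g_k)\to[\eta,\eta']/(\eta,\eta')$.
\end{lemma}

\begin{proof}
The limit has one nonzero eigenvalue, which is simple and has eigenline $\R\eta$. So $g_k$ is eventually regular and $\R\omega_{A^+(g_k)}\to\R\eta$. Taking adjoints gives $\R\omega_{A^-(g_k)}\to\R\eta'$. The quotient $[\eta,\eta']/(\eta,\eta')$ depends only on these two lines.
\end{proof}

\subsection{Zariski closures}

\begin{definition}
A connected subgroup $H$ of $G$ is \emph{admissible} if it is $G$ itself, the split group $G_2$, or the irreducibly embedded $\mathrm{PSL}(2,\R)$.
\end{definition}

These groups are split and nested. Their positive weights on $V$ have the forms $(\mu_1,\mu_2,\mu_3)$, $(\mu+\nu,\mu,\nu)$ and $(3\mu,2\mu,\mu)$ respectively. After a conjugation we may assume the following.
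\begin{itemize}
\item[(H1)] $H$ has a Cartan decomposition $K_HA_H^+K_H$ with $K_H\subset K$ and $A_H^+\subset A^+$, and the interior of the chamber $A_H^+$ lies in the interior of $A^+$.
\item[(H2)] $H$ contains a unipotent element with a single Jordan block which preserves the flag of the ordered basis $e_1,e_2,e_3,e_0,e_{-3},e_{-2},e_{-1}$. It also contains an element exchanging $\R e_i$ and $\R e_{-i}$ for all $i$.
\end{itemize}
The two elements in (H2) are found in $\mathrm{PSL}(2,\R)$. Put
$$\otop=e_1\wedge e_2\wedge e_3,\qquad \obot=e_{-1}\wedge e_{-2}\wedge e_{-3},\qquad W_H=\mathrm{span}(H\otop).$$
By (H2), $\obot\in W_H$.

Let $\Delta$ be a Zariski dense subgroup of $H$. By a theorem of Benoist and Labourie \cite{BL}, $\Delta$ contains an element whose hyperbolic part is conjugate into the interior of $A_H^+$. We fix such an element $h$, which is regular by (H1), and write
$$\omega_\pm=\omega_{A^\pm(h)},\qquad \mathcal O=\Delta\,\omega_+\subset\mathcal C.$$

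\begin{lemma}\label{lem:zariski}
The following hold.
\begin{enumerate}
\item If $g,g'\in H$ are regular, then $tA^+(g)\cap A^+(g')=0$ for some $t\in\Delta$.
\item There is a finite set $T\subset\Delta$ such that the vectors $t\omega_+$, $t\in T$, span $W_H$ and satisfy $(t\omega_+,\omega_-)>0$.
\item For all $\omega,\omega'\in\mathcal O$, the map $(\,\cdot\,,\omega')\omega$ is a limit in $\mathrm{End}(W)$ of positive multiples of elements of $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The hyperbolic part of a regular element of $H$ is conjugate in $H$ into $A_H^+$. So its expanding plane lies in the $H$-orbit of $\mathrm{span}(e_1,e_2,e_3)$. By (H2), the polynomial $t\mapsto(t\omega_{A^+(g)},\omega_{A^+(g')})$ does not vanish identically on $H$, and hence it does not vanish identically on $\Delta$.

(2) Let $\phi$ be a nonzero linear form on $W_H$. Then $\phi(t\omega_+)$ and $(t\omega_+,\omega_-)$ are nonzero polynomials on the irreducible variety $H$. Their product is therefore nonzero at some $t\in\Delta$.

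(3) Let $\rho$ be the top eigenvalue of $h$ on $W$. As $n\to\infty$, the maps $\rho^{-n}h^{\pm n}$ converge to positive multiples of $(\,\cdot\,,\omega_\mp)\omega_\pm$. By (1), applied to $h^{-1}$, there is $t\in\Delta$ with $(t\omega_-,\omega_-)>0$. Then $\rho^{-2n}h^nth^{-n}$ converges to a positive multiple of $(\,\cdot\,,\omega_+)\omega_+$. Now multiply on both sides by elements of $\Delta$.
\end{proof}

We fix $T$ as in (2) and put
$$\omega_0=\sum_{t\in T}t\omega_+\in\mathcal C .$$

\section{Properly discontinuous groups}

In this section $\Gamma$ acts properly discontinuously on $V$, and $\Delta=L(\Gamma)$ is a Zariski dense subgroup of an admissible group $H$. Cocompactness is not assumed.

\subsection{The Margulis invariant}

We call $\gamma=(g,w)$ regular if $g$ is regular. Its \emph{Margulis invariant} is $\alpha(\gamma)=\ip{w}{v(g)}$. Since $g-1$ is invertible on $A^+(g)+A^-(g)$, there is a point $z$ with $\gamma z=z+\alpha(\gamma)v(g)$. Thus $\alpha$ is invariant under conjugation in $\Gamma$. We include a proof of the known sign lemma.

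\begin{lemma}[\cite{Mar,AMS02}]\label{lem:sign}
There are no regular $\gamma_1,\gamma_2\in\Gamma$ with $\alpha(\gamma_1)>0>\alpha(\gamma_2)$.
\end{lemma}

\begin{proof}
Suppose that there are. Let $g_i$, $v_i$, $z_i$ and $A_i$ be the linear part, fixed vector, point and expanding plane of $\gamma_i$. By Lemma \ref{lem:zariski}(1) we may conjugate $\gamma_2$ so that $A_1\cap A_2=0$. The affine subspaces $z_i+A_i^\perp$ then meet in a line $y_t=y_0+t\,v(A_1,A_2)$. By Lemma \ref{lem:cone}(2),
$$y_t=z_1+(t+O(1))v_1+a_1=z_2-(t+O(1))v_2+a_2,$$
where $a_i\in A_i$ and $|a_i|=O(t)$ as $t\to+\infty$.

Put $k=\lfloor t/\alpha(\gamma_1)\rfloor$ and $l=\lfloor t/|\alpha(\gamma_2)|\rfloor$. Since $g_i^{-1}$ contracts $A_i$ exponentially, both $\gamma_1^{-k}y_t$ and $\gamma_2^{-l}y_t$ remain bounded. By properness, $\gamma_2^{-l}\gamma_1^k$ takes only finitely many values. Hence a positive power of $\gamma_1$ equals a positive power of $\gamma_2$, which contradicts $A_1\neq A_2$.
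\end{proof}

Conjugation by $x\mapsto-x$ changes the sign of $\alpha$ and preserves linear parts. From now on we assume that
\begin{equation}\label{eq:sign}
\alpha(\gamma)\ge0\quad\text{for every regular }\gamma\in\Gamma .
\end{equation}

\subsection{Positivity for arbitrary elements}

For any $\gamma=(g,w)\in\Gamma$ define
$$r(\gamma)=\min\{|p|+|q| \ : \ w=p+gq\},\qquad m_\gamma(\omega,\omega')=\ip{w}{[g\omega,\omega']}.$$
If $w=p+gq$, then $\gamma(-q)=p$. So properness implies that $r(\gamma)\to\infty$ as $\gamma$ leaves every finite subset of $\Gamma$. Moreover
\begin{equation}\label{eq:split}
m_\gamma(\omega,\omega')=\ip{p}{[g\omega,\omega']}+\ip{q}{[\omega,g^{-1}\omega']}.
\end{equation}

\begin{proposition}\label{prop:pos}
Let $\gamma_k=(g_k,w_k)$ be distinct elements of $\Gamma$, and put $r_k=r(\gamma_k)$. Along a subsequence, $m_{\gamma_k}/(r_k\|g_k\|)$ converges to a bilinear form $m$ which is nonzero on $W_H\times W_H$ and nonnegative on $\mathcal O\times\mathcal O$.
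\end{proposition}

\begin{proof}
Write $g_k=\kappa_ka_k\kappa_k'$ as in (H1). There is a unique decomposition $w_k=p_k+g_kq_k$ with
$$\kappa_k^{-1}p_k\in\mathrm{span}(e_0,e_{-1},e_{-2},e_{-3}),\qquad \kappa_k'q_k\in\mathrm{span}(e_1,e_2,e_3).$$
The map $a_k$ has norm at most $1$ on the first span, and $a_k^{-1}$ has norm at most $1$ on the second. Hence $r_k\le|p_k|+|q_k|\le2r_k$. Pass to a subsequence along which
$$\kappa_k\to\kappa,\quad\kappa_k'\to\kappa',\quad p_k/r_k\to p,\quad q_k/r_k\to q,\quad g_k/\|g_k\|\to u\in\mathrm{End}(W).$$
Then $(p,q)\ne(0,0)$, and $g_k^{-1}/\|g_k\|$ converges to the adjoint $u^*$. By \eqref{eq:split}, the limit form exists and equals
$$m(\omega,\omega')=\ip{p}{[u\omega,\omega']}+\ip{q}{[\omega,u^*\omega']}.$$
Note that $u\kappa'^{-1}\otop=\kappa\otop$ and $u^*\kappa\obot=\kappa'^{-1}\obot$. In particular, the form $(u\,\cdot\,,\,\cdot\,)$ is nonzero on $W_H\times W_H$.

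\smallskip
{\bf Step 1}: $m$ is nonzero on $W_H\times W_H$.

The subspace $[\otop,W_H]$ contains $[\otop,\obot]=\pm e_0$, and it is invariant under the unipotent element of (H2). So it contains $e_0,e_1,e_2,e_3$. Applying the second element of (H2), we see that $[W_H,\obot]$ contains $e_0,e_{-1},e_{-2},e_{-3}$.

Since $\kappa'q\wedge\otop=0$, we have
$$m(\kappa'^{-1}\otop,\kappa\omega')=\ip{\kappa^{-1}p}{[\otop,\omega']}.$$
If $p\ne0$, this is nonzero for some $\omega'\in W_H$. If $p=0$, then $q\neq0$, and
$$m(\kappa'^{-1}\omega,\kappa\obot)=\ip{\kappa'q}{[\omega,\obot]}$$
is nonzero for some $\omega\in W_H$. As $\kappa$ and $\kappa'$ preserve $W_H$, the claim follows.

\smallskip
{\bf Step 2}: $m(\omega,\omega')\ge0$ if $\omega,\omega'\in\mathcal O$ and $(u\omega,\omega')\neq0$.

By Lemma \ref{lem:cone}(1), $(u\omega,\omega')>0$. By Lemma \ref{lem:zariski}(3), there are $\eta_k=(h_k,b_k)\in\Gamma$ such that positive multiples of $h_k$ converge to $(\,\cdot\,,\omega')\omega$. Repeating terms of this sequence, we may arrange that $|b_k|/r_k\to0$.

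Positive multiples of $g_kh_k$ converge to $(\,\cdot\,,\omega')u\omega$, and positive multiples of $h_kg_k$ converge to $(\,\cdot\,,u^*\omega')\omega$. By Lemma \ref{lem:limit}, $\gamma_k\eta_k$ is eventually regular and
$$v(g_kh_k)\to\frac{[u\omega,\omega']}{(u\omega,\omega')},\qquad v(h_kg_k)\to\frac{[\omega,u^*\omega']}{(u\omega,\omega')}.$$
The translation part of $\gamma_k\eta_k$ is $p_k+g_k(q_k+b_k)$, and $g_k^{-1}v(g_kh_k)=v(h_kg_k)$. Therefore
$$\frac{\alpha(\gamma_k\eta_k)}{r_k}=\frac{\ip{p_k}{v(g_kh_k)}+\ip{q_k+b_k}{v(h_kg_k)}}{r_k}\longrightarrow\frac{m(\omega,\omega')}{(u\omega,\omega')}.$$
The claim now follows from \eqref{eq:sign}.

\smallskip
{\bf Step 3}: $m(\omega,\omega')\geq0$ for all $\omega,\omega'\in\mathcal O$.

Write $\omega=s\omega_+$ and $\omega'=s'\omega_+$ with $s,s'\in\Delta$. For each $n$, the vectors $sh^nt\omega_+$, $t\in T$, span $W_H$, and the same holds with $s'$. So there are $t_n,t_n'\in T$ such that Step 2 applies to the pair $sh^nt_n\omega_+$, $s'h^nt_n'\omega_+$. By Lemma \ref{lem:zariski}(2), the rays through these two vectors converge to the rays through $\omega$ and $\omega'$. The claim follows by continuity.
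\end{proof}

\begin{corollary}\label{cor:pos}
There is $c>0$ such that the following hold for $\gamma=(g,w)\in\Gamma$.
\begin{enumerate}
\item $m_\gamma(\omega_0,\omega_0)\ge c\,r(\gamma)\|g\|$ for all but finitely many $\gamma$.
\item $(g\omega_0,\omega_0)\ge c\|g\|$ for all $\gamma$.
\item For every $C$, only finitely many $\gamma$ satisfy $\|g\|\le C$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $m$ be any limit form as in Proposition \ref{prop:pos}. The numbers $m(t\omega_+,t'\omega_+)$, with $t,t'\in T$, are nonnegative and not all zero. So $m(\omega_0,\omega_0)>0$, and no sequence of distinct elements can violate (1) with constants tending to $0$.

(2) The numbers $(gt\omega_+,t'\omega_+)$ are nonnegative, so their sum bounds the norm of the form $(g\,\cdot\,,\,\cdot\,)$ on $W_H$, up to a fixed factor. If $g=\kappa a\kappa'$ as in (H1), this form takes the value $\pm\|g\|$ on the unit vectors $\kappa'^{-1}\otop$ and $\kappa\obot$.

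(3) Otherwise there are distinct $\gamma_k$ with $g_k\to g\in H$. The limit form is then $m(\omega,\omega')=\ip{w}{[g\omega,\omega']}$ for some $w\in V$. For $\omega\in\mathcal O$, the vector $g^{-1}\omega=\lim g_k^{-1}\omega$ lies in the closure of $\mathcal O$. Hence the skew form $\ip{w}{[\omega,\omega']}$ is nonnegative on $\mathcal O\times\mathcal O$, and so it vanishes there. Thus $m$ vanishes on $W_H\times W_H$, a contradiction.
\end{proof}

\section{Crystallographic groups}

We keep the hypotheses of Section 3 and suppose in addition that $\Gamma$ is torsion-free and cocompact. We will reach a contradiction.

\subsection{A vector field}

Choose a compact set $D\subset V$ and a continuous function $f\ge0$ supported in $D$ such that $\sum_{\gamma}f(\gamma^{-1}x)=1$ for all $x$. Since $G/K$ is contractible, there is a continuous $\Gamma$-equivariant map $V\to G/K$. Let $s(x)\in G$ be the positive definite symmetric matrix representing the image of $x$. It depends continuously on $x$. By equivariance,
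\begin{equation}\label{eq:bdd}
s(x)^{-1}L(\gamma)\ \text{ lies in a fixed compact subset of $G$ whenever } x\in\gamma D .
\end{equation}
Define continuous maps
$$\Omega(x)=\frac1{\|s(x)\|}\sum_{\gamma\in\Gamma}f(\gamma^{-1}x)\,L(\gamma)\omega_0\in\mathcal C,\qquad \Phi(x)=[\Omega(x),\omega_0]\in V .$$
By \eqref{eq:bdd}, $\Omega(x)=s(x)\tilde\omega(x)/\|s(x)\|$ with $\tilde\omega(x)$ bounded.

For each $x$ choose a decomposition $s(x)=\kappa a\kappa^{-1}$ with $\kappa\in K$ and $a\in A^+$. This choice need not be continuous. Let $\lambda_i=\lambda_i(x)$ be the entries of $a$, and put $E_i=\kappa e_i$ and $F_i=\kappa f_i$. Thus $F_1,F_2,F_3$ is an orthonormal basis of $P$. Write $x=\sum x_iE_i$ and $\Phi(x)=\sum\Phi_iE_i$, and set
$$r(x)=|x_0|+\sum_{i=1}^3\Big(|x_{-i}|+\frac{|x_i|}{\lambda_i}\Big).$$
Up to a bounded factor, $r(x)$ is the minimum of $|p|+|q|$ over all decompositions $x=p+s(x)q$. By \eqref{eq:bdd}, $r(x)+1$ and $r(\gamma)+1$ are therefore comparable when $x\in\gamma D$. Together with Corollary \ref{cor:pos}(3), this gives
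\begin{equation}\label{eq:infty}
r(x)\to\infty\quad\text{and}\quad\lambda_1(x)\to\infty\qquad\text{as }|x|\to\infty .
\end{equation}

\begin{lemma}\label{lem:field}
There are $c_1>0$ and $C_1\geq1$ such that the following hold when $|x|$ is large.
\begin{enumerate}
\item $\ip{x}{\Phi(x)}\ge c_1r(x)$.
\item If $\Phi(x)\in P$, then $\lambda_3\le C_1$.
\item If $\Phi(x)=\beta_1F_1+\beta_3F_3$, then $|\beta_1|\le C_1/\lambda_1$ and $|\beta_3|\le C_1/\lambda_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $x\in\gamma D$ and $\gamma=(g,w)$, then $x=w+gb$ with $b\in D$. Hence
$$\ip{x}{[g\omega_0,\omega_0]}=m_\gamma(\omega_0,\omega_0)+\ip{b}{[\omega_0,g^{-1}\omega_0]}\ge\big(c\,r(\gamma)-O(1)\big)\|g\|$$
by Corollary \ref{cor:pos}(1). Now average over $\gamma$ and use \eqref{eq:bdd} and \eqref{eq:infty}.

(2) Comparing the eigenvalues of $s(x)$ on $W$ gives
$$\Omega(x)=\theta\,E_1\wedge E_2\wedge E_3+O(1/\lambda_3)$$
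for some $\theta\in\R$. Both $\det(E_0\wedge E_1\wedge E_2\wedge E_3\wedge\omega_0)$ and $(E_1\wedge E_2\wedge E_3,\omega_0)$ equal, up to sign, the coefficient of $E_{-1}\wedge E_{-2}\wedge E_{-3}$ in $\omega_0$. Thus
$$|\Phi_0|=(\Omega(x),\omega_0)+O(1/\lambda_3).$$
By Corollary \ref{cor:pos}(2), the first term is bounded below by a positive constant. If $\Phi(x)\in P$, then $\Phi_0=0$, so $\lambda_3$ is bounded.

(3) The vector $s(x)^{-1}\Phi(x)=[\tilde\omega(x),s(x)^{-1}\omega_0]/\|s(x)\|$ is bounded. Its $E_{-1}$-coordinate is $\lambda_1\Phi_{-1}=-\lambda_1\beta_1/\sqrt2$, which gives the first bound.

For the second, let $E_1\wedge E_2\wedge\tau$ be the component of $\Omega(x)$ in $E_1\wedge E_2\wedge\kappa N$. On every other basis vector $E_i\wedge E_j\wedge E_k$, the eigenvalue of $s(x)$ is at most $\lambda_1\lambda_3=\|s(x)\|/\lambda_2$. Therefore
$$\Omega(x)=E_1\wedge E_2\wedge\tau+O(1/\lambda_2).$$
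If $\tau=0$, then $\Phi(x)=O(1/\lambda_2)$ and we are done. Otherwise, since $\tau\perp F_1$,
$$\beta_3\ip{\tau}{F_3}=\ip{\tau}{\Phi(x)}=\det(\tau\wedge\Omega(x)\wedge\omega_0)=O(|\tau|/\lambda_2).$$
By Lemma \ref{lem:cone}(3), $|\ip{\tau}{F_3}|\ge|\tau|/\sqrt2$, and the bound follows.
\end{proof}

\subsection{The singular set}

Fix $\ell\ge C_1$ such that $C_1^2/\ell\le c_1/4$. Choose a continuous function $\psi:(0,\infty)\to[0,1]$ satisfying
$$\psi(\lambda)=\psi(1/\lambda),\qquad\psi=0\ \text{ on }[1,\ell],\qquad\psi=1\ \text{ on }[2\ell,\infty).$$
The symmetric matrix $\psi(s(x))$ depends continuously on $x$. It preserves $P$, since $\psi(s(x))F_i=\psi(\lambda_i)F_i$. Let $Q_x$ be the quadratic form it defines on $P$.

Choose $R$ so large that, for $|x|\ge R$, Lemma \ref{lem:field} holds and
$$\lambda_1(x)\ge2\ell,\qquad C_1/\lambda_1(x)\le c_1/4 .$$

\begin{definition}
The \emph{singular set} $Z$ consists of the points $x$ with $|x|\ge R$ such that $\Phi(x)\in P$ and the restriction of $Q_x$ to the plane $P\cap\Phi(x)^\perp$ is a multiple of the Euclidean form.
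\end{definition}

By Lemma \ref{lem:field}(1), $\Phi$ has no zero in $\{|x|\geq R\}$, so $Z$ is closed. The condition says that $\Phi(x)$ is normal to a circular section of $Q_x$, like an optic axis of a biaxial crystal. We first show that $Z$ is large.

\begin{proposition}\label{prop:euler}
Let $\Sigma$ be the boundary of a smooth compact domain which contains the ball $\{|x|\le R\}$ in its interior. Then $\Sigma\cap Z\neq\emptyset$.
\end{proposition}

\begin{proof}
On $\{|x|\geq R\}$ we have $x\cdot J\Phi(x)>0$. So $J\Phi$ is homotopic to the identity through nowhere vanishing maps, and $\Phi/|\Phi|:\Sigma\to S^6$ has degree $\pm1$.

Suppose that $\Sigma\cap Z=\emptyset$, and let $S^2$ be the unit sphere of $P$. Approximate $\Phi/|\Phi|$ uniformly by a smooth map $\phi:\Sigma\to S^6$ transverse to $S^2$. By compactness, if the approximation is close enough, there is no $x\in\phi^{-1}(S^2)$ at which $Q_x$ restricts to a multiple of the Euclidean form on $T_{\phi(x)}S^2=P\cap\phi(x)^\perp$.

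The preimage $Y=\phi^{-1}(S^2)$ is a closed oriented surface, and $\phi:Y\to S^2$ has degree $\pm1$. Let $\mathcal L$ be the bundle of traceless quadratic forms on the tangent planes of $S^2$. As an oriented plane bundle, $\mathcal L$ is the square of the complex line bundle $TS^2$, so its Euler number is $4$. Hence $\phi^*\mathcal L$ has Euler number $\pm4$ on $Y$. But the traceless part of $Q_x$ on $T_{\phi(x)}S^2$ is a nowhere vanishing section of $\phi^*\mathcal L$. This is a contradiction.
\end{proof}

Next we show that the points of $Z$ are very special. Write $\hat x=x/|x|$.

\begin{proposition}\label{prop:shape}
There is $C_2$ such that every $x\in Z$ satisfies
$$\lambda_2(x)\le2\ell,\qquad \min_\pm|\hat x\pm E_1|\le\frac{C_2}{\lambda_1(x)},\qquad r(x)\le\frac{C_2|x|}{\lambda_1(x)}.$$
In particular, $|x|/\lambda_1(x)\to\infty$ as $|x|\to\infty$ in $Z$.
\end{proposition}

\begin{proof}
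By Lemma \ref{lem:field}(2), $\lambda_3\le C_1\le\ell$. Also $\lambda_1\ge2\ell$. So in the basis $F_1,F_2,F_3$,
$$Q_x(y)=y_1^2+\sigma y_2^2,\qquad\text{where }\sigma=\psi(\lambda_2)\in[0,1].$$
Every plane in $P$ meets both $\mathrm{span}(F_1,F_2)$ and $\mathrm{span}(F_2,F_3)$ nontrivially. Hence, if $Q_x$ is a multiple of the Euclidean form on a plane, the multiple is $\sigma$. The form
$$Q_x(y)-\sigma|y|^2=(1-\sigma)y_1^2-\sigma y_3^2$$
then vanishes on that plane, which is therefore given by $\sqrt{1-\sigma}\,y_1=\pm\sqrt\sigma\,y_3$. It follows that
$$\Phi(x)=\beta_1F_1+\beta_3F_3,\qquad \beta_1^2=(1-\sigma)|\Phi(x)|^2,\qquad\beta_3^2=\sigma|\Phi(x)|^2 .$$

If $\beta_3\ne0$, then $\sigma>0$ and $\lambda_2>\ell$. So in all cases $|\beta_3|\le C_1/\ell$, by Lemma \ref{lem:field}(3). We also have $|x_{-1}|\le r(x)$ and $|x_3|+|x_{-3}|\le C_1r(x)$. By Lemma \ref{lem:field}(1) and the choices of $\ell$ and $R$,
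\begin{align*}
c_1r(x)&\le|\beta_1||x_1|+|\beta_1||x_{-1}|+|\beta_3|(|x_3|+|x_{-3}|)\\
&\le|\beta_1||x_1|+\tfrac14c_1r(x)+\tfrac14c_1r(x).
\end{align*}
Thus $\beta_1\ne0$, so $\sigma<1$ and $\lambda_2\le2\ell$. Moreover
$$r(x)\le\frac{2C_1}{c_1}\cdot\frac{|x_1|}{\lambda_1},$$
which gives the third inequality. Finally, $\lambda_2\le2\ell$ implies
$$|x-x_1E_1|\le2\ell\,r(x)=O(|x|/\lambda_1),$$
which gives the second. The last assertion follows from \eqref{eq:infty}.
\end{proof}

\begin{remark}
If $H\ne G$, then $\lambda_1\le\lambda_2^2$ on $A_H^+$. By \eqref{eq:bdd}, \eqref{eq:infty} and Proposition \ref{prop:shape}, the set $Z$ is then bounded, and this already contradicts Proposition \ref{prop:euler}. The next subsection is needed only for $\SO(4,3)$.
\end{remark}

\subsection{Chains in the singular set}

Let $S=\{\gamma\in\Gamma:\gamma D\cap D\ne\emptyset\}$, a finite set containing the identity. Write $\lambda(x)=\lambda_1(x)$, which is the operator norm of $s(x)$ on $V$. By \eqref{eq:bdd}, there is $M>0$ such that
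\begin{equation}\label{eq:step}
|\log\lambda(x)-\log\lambda(y)|\le M\qquad\text{if }x\in\gamma D,\ y\in\gamma'D,\ \gamma^{-1}\gamma'\in S .
\end{equation}

\begin{lemma}\label{lem:tube}
Consider points $x\in Z\cap\gamma D$ and $y\in Z\cap\gamma'D$.
\begin{enumerate}
\item There is a finite set $\mathcal F\subset\Gamma$, containing the identity, with the following property. If $|x|$ is large, $|\log\lambda(x)-\log\lambda(y)|\le M$ and $|\hat x-\hat y|\le1/\lambda(x)$, then $\gamma^{-1}\gamma'\in\mathcal F$.
\item For every finite set $\mathcal F'\subset\Gamma$ there is $C$ with the following property. If $|x|$ is large and $\gamma^{-1}\gamma'\in\mathcal F'$, then $|x-y|\le C\lambda(x)$ and $|\hat x-\hat y|\le1/\lambda(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda=\lambda(x)$.

(1) Write $s(x)=\kappa a\kappa^{-1}$ and $s(y)=\kappa'a'\kappa'^{-1}$, and let $k=\kappa^{-1}\kappa'\in K$. By Proposition \ref{prop:shape}, $ke_1=\pm e_1+O(1/\lambda)$. Thus $k_{i,1}=O(1/\lambda)$ for $i\ne1$. Since $ke_1$ is a null vector and $|k_{1,1}|\ge1/2$, we get the better bound $k_{-1,1}=O(1/\lambda^2)$. Since $k$ is orthogonal and commutes with $J$, we also have $k_{-1,j}=k_{1,-j}=O(1/\lambda)$ for $j\ne-1$.

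The diagonal entries of $a$ and $a'$ with index $\pm1$ are comparable to $\lambda^{\pm1}$, and all the others lie in $[1/(2\ell),2\ell]$. The estimates above therefore show that every entry of $a^{-1}ka'$ is bounded. So $s(x)^{-1}s(y)$ is bounded, and by \eqref{eq:bdd} so is $L(\gamma^{-1}\gamma')$. Now apply Corollary \ref{cor:pos}(3).

(2) The points $\gamma^{-1}x$ and $\gamma^{-1}y$ lie in a compact set depending only on $\mathcal F'$. By \eqref{eq:bdd}, $y-x=s(x)b$ with $b$ bounded. Proposition \ref{prop:shape} then gives
$$y-x=O(\lambda)E_1+O(1)=O(\lambda)\hat x+O(1).$$
This proves the first inequality. Since $\lambda/|x|\to0$, it also gives $|\hat x-\hat y|=O(1/|x|)$, which is at most $1/\lambda$ when $|x|$ is large.
\end{proof}

\begin{proposition}\label{prop:chain}
There is no infinite sequence of distinct elements $\gamma_0,\gamma_1,\ldots$ of $\Gamma$ such that $\gamma_i^{-1}\gamma_{i+1}\in S$ and $\gamma_iD\cap Z\neq\emptyset$ for all $i$.
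\end{proposition}

\begin{proof}
Suppose that there is one, and choose $y_i\in\gamma_iD\cap Z$. By properness $|y_i|\to\infty$. Discarding finitely many terms, we may assume that both parts of Lemma \ref{lem:tube} apply to every $y_i$, with $\mathcal F'=\mathcal FS\mathcal FS$.

Define the \emph{level} of $i$ to be $\lfloor\log\lambda(y_i)/M\rfloor$. By \eqref{eq:step}, consecutive levels differ by at most $1$. By \eqref{eq:infty}, the levels tend to infinity.

\smallskip
{\bf Claim}: If $i\le i'$ both have level $j$ and every index between them has level at most $j$, then $\gamma_i^{-1}\gamma_{i'}\in\mathcal F$.

\smallskip
We use induction on $i'-i$, the case $i=i'$ being trivial. Let $n$ be the largest index of level $j$ with $i\le n<i'$. By induction, $\gamma_i^{-1}\gamma_n\in\mathcal F$.

If $i'=n+1$, then $\gamma_n^{-1}\gamma_{i'}\in S$. Otherwise $n+1$ and $i'-1$ both have level $j-1$, and every index between them has level at most $j-1$. In that case induction gives $\gamma_n^{-1}\gamma_{i'}\in S\mathcal FS$.

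In both cases $\gamma_i^{-1}\gamma_{i'}\in\mathcal F'$. Lemma \ref{lem:tube}(2) gives $|\hat y_i-\hat y_{i'}|\le1/\lambda(y_i)$. Since $i$ and $i'$ have the same level, Lemma \ref{lem:tube}(1) gives $\gamma_i^{-1}\gamma_{i'}\in\mathcal F$. This proves the claim.

\smallskip
For each $j$ greater than the level of $0$, let $i_j$ be the first index of level $j$. The claim applies to $i_j$ and $i_{j+1}-1$. Hence $\gamma_{i_j}^{-1}\gamma_{i_{j+1}}\in\mathcal FS\subset\mathcal F'$, and Lemma \ref{lem:tube}(2) yields
$$|y_{i_{j+1}}-y_{i_j}|\le C\lambda(y_{i_j})\le Ce^{M(j+1)} .$$
Summing this geometric series, we obtain $|y_{i_j}|=O(e^{Mj})=O(\lambda(y_{i_j}))$. This contradicts the last assertion of Proposition \ref{prop:shape}.
\end{proof}

\subsection{Proofs of the main results}

\begin{theorem}\label{thm:main}
No crystallographic subgroup of $\Aff(V)$ has a finite index subgroup whose linear part is a Zariski dense subgroup of an admissible group.
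\end{theorem}

\begin{proof}
A crystallographic group is finitely generated. So by Selberg's lemma it suffices to exclude a group $\Gamma$ satisfying the standing hypotheses of this section.

Form the graph whose vertices are the $\gamma\in\Gamma$ with $\gamma D\cap Z\ne\emptyset$, two of them being adjacent when $\gamma D\cap\gamma'D\ne\emptyset$. It is locally finite. By Proposition \ref{prop:chain} and K\"onig's lemma, all of its components are finite.

Let $\mathcal V$ be the union of the components that contain some $\gamma$ for which $\gamma D$ meets the ball $\{|x|\le R\}$. This is a finite set. Put
$$Z_0=Z\cap\bigcup_{\gamma\in\mathcal V}\gamma D,\qquad Z_1=Z\cap\bigcup_{\gamma\notin\mathcal V}\gamma D .$$
Then $Z=Z_0\cup Z_1$, the set $Z_0$ is compact, and $Z_1$ is closed and disjoint from both $Z_0$ and the ball. Choose a smooth compactly supported function equal to $1$ on the ball and on $Z_0$, and equal to $0$ on $Z_1$. A regular level set of this function, at a value in $(0,1)$, is disjoint from $Z$. This contradicts Proposition \ref{prop:euler}.
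\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.1}]
The real points of the Zariski closure have finitely many connected components. A finite index subgroup therefore has linear part Zariski dense in $G$ or in the connected split group $G_2$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proposition}\label{prop:red}
Let $\Gamma<\Aff(\R^7)$ be crystallographic, and let $\mathbf H$ be the Zariski identity component of the Zariski closure of $L(\Gamma)$. Then $\mathbf H$ acts reducibly on $\R^7$.
\end{proposition}

\begin{proof}
Passing to a finite index subgroup, we may assume that $\Gamma$ is torsion-free and $L(\Gamma)\subset\mathbf H$. If $\gamma=(g,w)\in\Gamma$ and $\det(g-1)\neq0$, then $\gamma$ has a fixed point. By properness it has finite order, so it is trivial, which is absurd. Hence the polynomial $\det(g-1)$ vanishes on $L(\Gamma)$, and therefore on $\mathbf H$.

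Suppose that $\mathbf H$ is irreducible. Since $7$ is odd, it is absolutely irreducible. Since $7$ is prime, its complexification is a simple group, possibly multiplied by the scalars. The simple groups with an irreducible $7$-dimensional representation give $\mathrm{SL}_7$, $\SO_7$, $G_2$ and $\mathrm{PGL}_2$. The identity $\det(g-1)=0$ excludes the scalars and $\mathrm{SL}_7$. So $\mathbf H$ is simple and preserves a nondegenerate quadratic form. This form is unique up to a scalar, so it may be taken real. Up to sign, its signature is $(7,0)$, $(6,1)$, $(5,2)$ or $(4,3)$.

A crystallographic group whose linear part preserves a form of one of the first three signatures is virtually solvable, by Bieberbach's theorem, \cite{GK} and \cite{AMS05} respectively. This is impossible because $\mathbf H$ is simple.

In signature $(4,3)$, the uniqueness of the form shows that $\mathbf H(\R)$ is noncompact. Its identity component is then admissible, contrary to Theorem \ref{thm:main}.
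\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.2}]
By Clifford's theorem, $\R^7$ is a direct sum of irreducible $\mathbf H$-modules of equal dimension. By Proposition \ref{prop:red} this dimension is $1$. So $\mathbf H$ is abelian, and $\Gamma$ is virtually solvable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1.3}]
Write the manifold as $\Gamma\backslash\R^7$. By Proposition \ref{prop:red}, the linear part of a finite index subgroup of $\Gamma$ preserves a nonzero proper subspace of $\R^7$. The translates of this subspace descend to a parallel foliation of the corresponding cover.
\end{proof}

\end{document}
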